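\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sal}{\operatorname{Sal}}
\newcommand{\RA}{\mathsf{A}}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Artin groups of XXL type are virtually special and thin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an Artin group all of whose labels are at least $5$ virtually embeds in a right-angled Artin group. It follows that such a group is linear over $\mathbb{Z}$ and that, if it has $n \geq 3$ standard generators, it embeds as a thin subgroup of a uniform arithmetic lattice.
\end{abstract}

\maketitle

A subgroup of a lattice $\Gamma$ in a semisimple real algebraic group is called {\it thin} if it has infinite index in $\Gamma$ and is nevertheless Zariski-dense. Ballas--Long \cite{BL} asked which abstract groups are thin. Beyond free groups and surface groups \cite{KM}, the main sources of examples have been hyperbolic manifolds and reflection groups. Adapting an argument of Agol, Douba \cite{Dou} showed that irreducible right-angled Coxeter groups of rank at least $3$ are thin in uniform arithmetic lattices, and Audibert--Douba--Lee--Marquis \cite{ADLM} showed that they are virtually thin in $\mathrm{SL}_n(\mathbb{Z})$ for large $n$. For Artin groups, the closest relatives of Coxeter groups, the question meets a basic obstacle: most of them are not known to be linear.

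Let $S$ be a finite set, and fix a {\it label} $m_{st}=m_{ts} \in \{2,3,\ldots,\infty\}$ for each pair of distinct $s,t \in S$. The associated {\it Artin group} $A$ is generated by $S$, subject to the relations $sts\cdots = tst\cdots$, with $m_{st}$ letters on each side, for all $m_{st}<\infty$. Following \cite{HaeXXL}, we say that $A$ is of {\it XXL type} if all labels are at least $5$. We prove the following.

\begin{theorem}\label{main}
Every Artin group of XXL type has a finite-index subgroup that embeds in a finitely generated right-angled Artin group.
\end{theorem}

\begin{corollary}\label{thin}
Every Artin group $A$ of XXL type embeds in $\mathrm{SL}_N(\mathbb{Z})$ for some $N$, and in a uniform arithmetic lattice in $\mathrm{O}(p,q)$ for some $p,q \geq 1$. If $|S| \geq 3$, then $A$ embeds as a thin subgroup of a uniform arithmetic lattice in some semisimple real algebraic group.
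\end{corollary}

Artin groups of spherical type are linear \cite{Big, Kra, CW, Dig}, as are right-angled Artin groups \cite{DJ}. Those whose defining graph is a tree are graph manifold groups, and virtually embed in right-angled Artin groups by \cite{Liu, PW}. Haettel showed that Artin groups of XXL type are CAT(0) \cite{HaeXXL} and that certain triangle-free Artin groups act properly on CAT(0) cube complexes \cite{HaeCub}. Jankiewicz \cite{Jan} proved residual finiteness for many Artin groups on three generators. As far as we know, no Artin group of XXL type whose defining graph contains a triangle was known to be linear.

Following Haglund--Wise \cite{HW1}, we record the walls crossed by a path as a word in a right-angled Artin group. The walls we use come from the Coxeter group, and are far too few: they do not detect the commutator subgroup of a pure dihedral Artin group. However, everything they miss lies over a small neighborhood of a mirror (Lemma \ref{blocking}). The group lying over that neighborhood embeds in a right-angled Artin group (Lemma \ref{local}) and is a virtual retract of $A$ (Lemma \ref{retract}), and we use these retractions to refine the letters of the word. The commutation relations behind Lemma \ref{local} are akin to those studied by Jankiewicz--Schreve \cite{JS}, and local convexity in the Deligne complex is used as in Charney \cite{Cha}.

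Fix, then, an Artin group $A$ of XXL type. For $T \subset S$, the subgroup $A_T$ generated by $T$ is the Artin group on $T$ \cite{vdL}. After enlarging $S$, we may thus assume that for each $s$ there is a $t$ with $m_{st}<\infty$. Let $\pi : A \rightarrow W$ be the projection to the Coxeter group, and let $\Sigma$ be the Davis complex of $W$ (see \cite{Dav} for the facts that follow). It is obtained from the Cayley graph of $W$, with a single edge labeled $s$ between $w$ and $ws$, by attaching a $2m_{st}$-gon along each coset of each finite subgroup $\langle s,t\rangle$. Every edge lies in a polygon, and two polygons share at most a vertex or an edge. We write $2m \geq 10$ for the perimeter of whichever polygon is under discussion.

A {\it mirror} is a class of edges of $\Sigma$ under the equivalence relation generated by being opposite in a polygon. It consists of the edges inverted by some reflection, and it divides the vertices into two {\it half-spaces}. Two distinct mirrors {\it cross} if they have edges in a common polygon. The {\it carrier} $N(\rho)$ of a mirror $\rho$ is the union of the polygons containing an edge of $\rho$.

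The group $W$ is hyperbolic by Moussong's criterion, so it acts geometrically on the Niblo--Reeves cube complex \cite{NR}, whose hyperplanes correspond to the mirrors. By Haglund--Wise \cite{HW2}, there is a torsion-free normal subgroup $W_0$ of finite index for which the quotient cube complex is special. Thus, no element of $W_0$ exchanges the half-spaces of a mirror, or carries a mirror to one that crosses it. Moreover, each quasiconvex subgroup of $W_0$ is separable and is a retract of a finite-index subgroup \cite[Section~7]{HW1}. Note that $W_0$ acts freely on $\Sigma$ and that polygons embed in $W_0 \bs \Sigma$.

An {\it immersion} of $2$-complexes is a locally injective map taking cells homeomorphically to cells. A complex $Z$ immersed in $\Sigma$ or in $W_0 \bs \Sigma$ inherits labels on its edges. We call $Z$ {\it taut} if it is connected and every edge path labeled $s,t,s$ with $m_{st}<\infty$ lies on a polygon of $Z$.

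\begin{lemma}\label{taut}
A taut complex $Z$ immersed in $\Sigma$ is embedded and simply connected, and its $1$-skeleton is convex. In particular, a polygon not contained in $Z$ meets $Z$, if at all, in a path with at most two edges.
\end{lemma}

\begin{proof}
By Tits's solution of the word problem \cite[Theorem~3.4.2]{Dav}, the label of a path in $Z$ can be turned into any reduced word for the same element of $W$ by braid moves and deletions of subwords $ss$. Each of these moves can be performed by a homotopy in $Z$.
\end{proof}

For a taut $Y \subset \Sigma$, let $Y^+$ be the union of the polygons meeting $Y$. If $R$ is such a polygon and $R \not\subset Y$, we divide $\partial R$ into the {\it base} $R \cap Y$, the two adjacent edges, or {\it legs}, and the remaining path, or {\it top}. The top has at least six edges.

\begin{lemma}\label{examples}
\begin{enumerate}
\item[(a)] Each carrier $N(\rho)$ is taut, and its polygons meet only along edges of $\rho$, in the pattern of a tree.
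\item[(b)] The union of the polygons having a vertex in a given half-space is taut.
\item[(c)] If $Y$ is taut, then so is $Y^+$. It is obtained from $Y$ by attaching each leg along one endpoint, and then each new polygon along its base and legs, with no other identifications.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (c), glue the complex abstractly as described (in (a), glue the polygons only along edges of $\rho$). The result is immersed in $\Sigma$, so by Lemma \ref{taut} it suffices to check that it is taut. A path labeled $s,t,s$ lies on a polygon if one of its two interior vertices has valence $2$, if it uses an edge of $\rho$ in case (a), or if it meets $Y$ in case (c). Otherwise its middle edge would join two edges of $\rho$, or the outer ends of two legs, and there is no such edge. In (b), a path labeled $s,t,s$ either meets the half-space or lies in the carrier of its mirror.
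\end{proof}

For a complex $X$ immersed in $\Sigma$ or in $W_0 \bs \Sigma$, the {\it Salvetti complex} $\Sal(X)$ has the same vertices as $X$ and two oppositely directed edges for each edge of $X$. For each polygon and each of its vertices $v$, it has a $2$-cell with {\it source} $v$, attached along the two directed paths from $v$ to the opposite vertex. The directed loop of length $2$ over an edge of $X$ is the {\it meridian} of that edge. The universal cover $C$ of $\Sal(\Sigma)$ is the Cayley complex of $A$, and $\pi_1\Sal(W' \bs \Sigma)=\pi^{-1}(W')$ for $W' \subset W_0$. We say that two elements of $A$ are {\it joined over} $Y \subset \Sigma$ if some edge path between them in $C$ projects into $Y$.

If $R$ is a polygon, then $\Sal(R)$ is homotopy equivalent to the complement of $m$ lines through the origin in $\mathbb{C}^2$ \cite{Sal}. Hence opposite edges have freely homotopic meridians, and
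\begin{equation}\label{dihedral}
\pi_1\Sal(R)=\langle x_1,\ldots,x_m \mid z := x_m\cdots x_1 \text{ is central}\rangle,
\end{equation}
where the $x_i$ are the suitably based meridians of any $m$ consecutive edges. So for any path $I \subset \partial R$ with $m-1$ edges, we have
\begin{equation}\label{product}
\pi_1\Sal(R)=\pi_1\Sal(I)\times\langle z\rangle .
\end{equation}
This group embeds in $A$. Since $m \geq 5$, it follows that {\it over a path in $\partial R$ with at most four edges, each component of the Cayley graph of $A$ is a tree}. We call a component lying over a single edge a {\it line}; its vertex set is a coset of some $\langle s\rangle$.

\begin{lemma}\label{intersect}
If $a,a' \in A$ are joined over each of two taut subcomplexes $Y_1,Y_2$ of $\Sigma$, then they are joined over $Y_1 \cap Y_2$.
\end{lemma}

\begin{proof}
Let $D$ be the Deligne complex \cite{CD}, that is, the realization of the poset of cosets $gA_T$, where $T$ is empty, a singleton, or a pair $\{s,t\}$ with $m_{st}<\infty$. It is simply connected. The {\it chamber} of $g$ is the union of the simplices containing the vertex $\{g\}$. Make each triangle $\{g\} \subset gA_{\{s\}} \subset gA_{\{s,t\}}$ Euclidean, with respective angles $\pi/3$, $\pi/2$, $\pi/6$. The link of $\{g\}$ is a subdivided simplicial graph, and the link of $gA_{\{s\}}$ is complete bipartite. The link of $gA_{\{s,t\}}$ has a vertex for each line in this coset and an edge of length $\pi/3$ for each element, and has girth at least $2m_{st}$ by \cite[Lemma~6]{AS}. So $D$ is CAT(0).

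Let $Y$ be taut and let $U$ be a component of the Cayley graph over $Y$. Glue the chambers of the elements of $U$ abstractly, identifying the simplices with least vertex of type $T$ in the chambers of $g$ and $g'$ whenever $g$ and $g'$ are joined in $U$ by a path with labels in $T$. We claim that the resulting complex embeds in $D$ with convex image. By \cite[Proposition~II.4.14]{BH}, it suffices to show that its links embed as $\pi$-convex subgraphs. This is clear except at a vertex lying over a polygon $R \not\subset Y$. Such a vertex corresponds to a component $V$ over the path $R \cap Y$, which has at most two edges. Let $\ell_0,\ldots,\ell_k$, with $0 \leq k \leq 2$, be distinct lines over $R$ such that consecutive ones meet and such that $\ell_0$ and $\ell_k$ meet $V$. Their images, together with $R \cap Y$, lie in a path with at most four edges. So $V$ and the $\ell_i$ are subtrees of one tree. It follows that $V \cap \ell_0$ is connected and that the points $\ell_{i-1}\cap\ell_i$ lie in $V$. These are the required injectivity and $\pi$-convexity.

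Now let $U_1$, $U_2$, $U$ be the components of $a$ over $Y_1$, $Y_2$, $Y_1 \cap Y_2$, and let $E_1$, $E_2$, $E$ be the corresponding unions of chambers. Since $E_1 \cap E_2$ is convex and contains the vertex $\{a'\}$, it suffices to show that the closed subset $E$ is open in $E_1 \cap E_2$. Take a point in the chamber of some $b \in U$, and let $bA_T$ be the least vertex of the open simplex containing it. By the claim, the part $V_i$ of $U_i$ in $bA_T$ is connected. We must show that a coset $gA_{T'} \subset bA_T$ meeting both $V_1$ and $V_2$ meets $U$. This is clear if $|T| \leq 1$, if $T'=T$, or if some $V_i$ is all of $bA_T$. Otherwise, $V_1$ and $V_2$ lie over paths through $\pi(b)$ with at most two edges each, and $gA_{T'}$ lies over a vertex or an edge meeting both paths. All three images lie in a path with at most four edges. We thus have three pairwise intersecting subtrees of a tree, and they share a vertex. This vertex lies in the connected set $V_1 \cap V_2 \ni b$, and hence in $U$.
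\end{proof}

A {\it wall} is a class of edges of $C$ under the equivalence relation generated by being opposite in a $2$-cell. Each wall lies over a mirror, and its edges all pass from one fixed half-space to the other. Joining midpoints of opposite edges therefore realizes a wall as an embedded, two-sided graph, which separates $C$ into two components. Two distinct walls {\it cross} if they pass through a common $2$-cell, in which case their mirrors cross. Otherwise they are disjoint.

For the next three lemmas, fix a mirror $r$. Let $Y=N(r)$, and let $\mathcal{B}$ be the set of mirrors that have an edge in $Y^+$ but none in $Y$.

\begin{lemma}\label{blocking}
Let $a \in A$ lie over a vertex of $Y$, and let $a' \in A$.
\begin{enumerate}
\item[(a)] If no wall over a mirror in $\mathcal{B}$ separates $a$ from $a'$, then $a$ and $a'$ are joined over $Y^+$.
\item[(b)] Suppose $a$ and $a'$ are joined over $Y$, lie over the same half-space of $r$, and are initial vertices of edges of walls $h$ and $h'$ over $r$. If $h \neq h'$, then a third wall over $r$ separates $h$ from $h'$.
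\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\rho \in \mathcal{B}$, let $H_\rho$ be the taut complex given by Lemma \ref{examples}(b) for the half-space of $\rho$ containing $Y$. The walls over $\rho$ are pairwise disjoint and do not separate $a$ from $a'$, so $a$ and $a'$ are joined over $H_\rho$. A fixed path from $a$ to $a'$ lies over all but finitely many $H_\rho$, and nonempty intersections of taut subcomplexes are taut. By Lemma \ref{intersect}, the elements $a$ and $a'$ are joined over $\bigcap_\rho H_\rho$. It remains to show that an edge $e$ of this intersection with an endpoint $w \in Y^+$ lies in $Y^+$.

This is clear if $w \in Y$. Otherwise $w$ lies on a polygon $R$ of $Y^+$ that is not in $Y$. Number its vertices cyclically so that the base has vertices $0,\ldots,k$ and $w$ has number $i$, where $k<i \leq m+1$. Let $\rho$ be the mirror through the edge $(j,j+1)$, where $j=\max\{k,i-2\}$. Then $\rho$ separates $w$ from the base of $R$. No vertex $y$ of $Y$ lies on the same side of $\rho$ as $w$: the vertex of $R$ nearest to $y$ is on the same side as $y$, and lies on a geodesic from $y$ to the base, hence in $Y$. So $\rho \in \mathcal{B}$. Since $e \subset H_\rho$, the edge $e$ lies in a polygon of $N(\rho)$. By Lemma \ref{examples}(a), this polygon is $R$ or shares with $R$ an edge of $\rho$ containing $w$. In the latter case $i=k+1$ and that edge is a leg. Either way, the polygon meets $Y$.

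(b) For $g \in A$, let $n(g)$ be the number of edges over $r$ that a path from $1$ to $g$ traverses forward, minus the number it traverses backward. This is independent of the path, and its parity determines the half-space over which $g$ lies. The {\it level} of an edge over $r$ is the value of $n$ at its initial vertex. It is constant on each wall, and a line over an edge of $r$ has exactly one edge of each level.

We claim that, in a component over $Y$, all edges over $r$ of a given level belong to one wall. By Lemma \ref{examples}(a), it suffices to prove this in a component over a single polygon $R$. The initial vertices of these edges lie over one of the two paths $I \subset \partial R$ with $m-1$ edges complementary to $r$. By (\ref{product}) they lie in a single component $V$ over $I$, since $n$ vanishes on $\pi_1\Sal(I)$ but not on $z$. For $v \in V$, the $2$-cell over $R$ with source $v$ meets one wall over $r$. Adjacent vertices of $V$ give the same wall, since their $2$-cells share an edge over $r$. This proves the claim.

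Thus $h$ and $h'$ contain edges of one line, whose levels differ by a nonzero even number. The wall through any edge between these two separates $h$ from $h'$.
\end{proof}

Let $\Lambda$ be the stabilizer of $r$ in $W_0$. It acts cocompactly on $Y$ and on $Y^+$. Set
\[
G_0=\pi_1\Sal(\Lambda\bs Y), \qquad G=\pi_1\Sal(\Lambda\bs Y^+).
\]
We write $\RA(\mathcal{T})$ for the right-angled Artin group on a graph $\mathcal{T}$, in which adjacent vertices commute. A {\it standard} subgroup is one generated by a set of vertices.

We will twice use the following construction. Let $\Pi$ be a finitely generated right-angled Artin group and $\mathcal{T}$ a finite graph, and choose a standard subgroup $\Pi_v$ for each vertex $v$ of $\mathcal{T}$. Let $\widetilde{\mathcal{T}}$ be the graph whose vertices are the pairs $(v,g\Pi_v)$, with $(v,g\Pi_v)$ adjacent to $(v',g\Pi_{v'})$ whenever $g \in \Pi$ and $v$ is adjacent to $v'$. Then
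\begin{equation}\label{semidirect}
\RA(\widetilde{\mathcal{T}})\rtimes\Pi=\big\langle\, \Pi,\ \RA(\mathcal{T}) \ \big|\ [v,\Pi_v]=1 \text{ for all } v \,\big\rangle
\end{equation}
is a finitely generated right-angled Artin group in which $\Pi$ is standard.

\begin{lemma}\label{local}
The group $G$ embeds in a finitely generated right-angled Artin group in such a way that $G_0$ is the preimage of a standard subgroup.
\end{lemma}

\begin{proof}
Let $R$ range over the polygons of $\Lambda\bs Y^+$ not in $\Lambda\bs Y$, and let $K_R \subset G_0$ be the image of the fundamental group of the Salvetti complex of the base of $R$.

We first show that, for each $R$, the group $G_0$ is isomorphic to a right-angled Artin group in which $K_R$ is standard. The complex $\Sal(\Lambda\bs Y)$ consists of the complexes $\Sal(Q)$, for $Q$ a polygon of $\Lambda\bs Y$, glued along meridians of edges of $r$. The two such meridians in $\Sal(Q)$ are freely homotopic. So $G_0$ is obtained by amalgamating the groups $\pi_1\Sal(Q)$ along a common element $x$ and adding stable letters that commute with $x$. Here, for each $Q$, we may choose which of its two edges of $r$ represents $x$, since the chosen incidences extend to a maximal tree. We may also choose any path with $m-1$ edges containing that edge. By (\ref{product}), these choices present $G_0$ as a right-angled Artin group whose generators include the meridians of the edges of the chosen paths. Now the base of $R$ contains no edge of $r$. If it is a single edge, we include that edge in a chosen path. If it has two edges, then they meet at an endpoint $w$ of an edge of $r$, and lie in two different polygons containing that edge. We choose that edge for both polygons, choose paths containing the two base edges, and base all three meridians at $w$. In each case a conjugate of $K_R$ is standard, which suffices.

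The base and legs of $R$ form a path with at most $4 \leq m-1$ edges. By Lemma \ref{examples}(c), (\ref{product}) and van Kampen's theorem, $G$ is obtained from $G_0$ as follows. Add a free generator for each leg, and possibly some further free generators for each $R$; we denote all of these by letters $u$. Then, for each $R$, add a generator $z_R$ that commutes with $K_R$ and with a conjugate $g_{R,u}\,u\,g_{R,u}^{-1}$, where $g_{R,u} \in G_0$, of each generator $u$ belonging to $R$. Therefore $G=\RA(\mathcal{G})\rtimes G_0$, where $\mathcal{G}$ is the graph with vertices $(z_R,gK_R)$ and $(u,g)$ for $g \in G_0$, in which $(z_R,gK_R)$ is adjacent to $(u,g\,g_{R,u})$ whenever $u$ belongs to $R$.

Let $\mathcal{T}$ be the finite graph joining each $z_R$ to the generators $u$ belonging to $R$. Let $\Pi$ be the product of copies of $G_0$ indexed by the edges $(R,u)$ of $\mathcal{T}$, where the $(R,u)$ factor is presented so that $K_R$ is standard. Let $\Pi_{z_R}$ consist of the elements whose $(R,u)$ coordinate lies in $K_R$ for all $u$, and let $\Pi_u$ consist of those whose $(R,u)$ coordinate is trivial for all $R$. Finally, let $\delta : G_0 \rightarrow \Pi$ be the diagonal map, and let $p \in \Pi$ have coordinates $g_{R,u}^{-1}$. The assignment
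\[
(z_R,gK_R)\mapsto(z_R,\delta(g)\Pi_{z_R}), \qquad (u,g')\mapsto(u,\delta(g')p\,\Pi_u)
\]
is injective and $\delta$-equivariant. If $u$ belongs to $R$, the only coordinate constrained by both cosets on the right is $(R,u)$, so they intersect exactly when $g'g_{R,u}^{-1} \in gK_R$. Thus $\mathcal{G}$ embeds as an induced subgraph of $\widetilde{\mathcal{T}}$. Hence $G$ embeds in the group (\ref{semidirect}), and the preimage of $\Pi$ is $G_0$.
\end{proof}

\begin{lemma}\label{retract}
There is a finite-index subgroup $W_r$ of $W_0$ containing $\Lambda$ such that:
\begin{enumerate}
\item[(a)] $\Lambda\bs Y^+$ embeds in $W_r\bs\Sigma$;
\item[(b)] no mirror in $\mathcal{B}$ is in the $W_r$-orbit of a mirror with an edge in $Y$;
\item[(c)] $\pi_1\Sal(W_r\bs\Sigma)$ retracts onto $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first single out a sparse family of mirrors, outside of which the retraction will kill all meridians. Let $Y_0=Y$ and $Y_{j+1}=Y_j^+$. The polygons of $Y_j$ not in $Y_{j-1}$ form {\it layer} $j$. Call the first and last edges of a top {\it extreme}. For a polygon in layer $j \geq 2$, number the edges $e_1,\ldots,e_{2m}$ cyclically, starting with the base, and do so $\Lambda$-equivariantly. The base edges are top edges of layer $j-1$. If there are two, they are extreme edges of two polygons of that layer with a common leg, by Lemma \ref{examples}(c). Edges opposite to base edges lie in the top, with at least $m-3 \geq 2$ top edges on either side.

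{\it Mark} all edges of $Y_1$. Inductively, in each polygon of layer $j \geq 2$, mark the edges opposite to the marked base edges; if there are two marked base edges, also mark $e_4$ and $e_{m+4}$, which are top edges as $m \geq 5$. No legs are marked in these layers. The marked edges form a $\Lambda$-invariant union of mirrors.

We claim that no polygon in layer $j \geq 3$ has two marked base edges. In layers $j \geq 2$, an extreme edge is marked only in a polygon with two marked base edges, so it suffices to treat $j=3$. If the claim failed there, two polygons of layer $2$ with two-edge bases would have a common leg. This leg starts at a vertex that is interior to a top of layer $1$ and that lies in just one extreme edge. Both bases contain that edge. So the two polygons share two edges, which is absurd.

Thus a polygon of layer $3$ has at most one marked top edge. We call these edges {\it exits}. A path along a mirror that leaves a polygon through its top climbs one layer at each later step. Every pair of opposite edges in a layer $j \geq 1$ includes a top edge, and polygons of $Y$ meet only along $r$. So for a marked mirror $\rho \neq r$, the polygons of $N(\rho)$ in $Y_3$ form a finite connected complex $F_\rho$, which meets the remaining polygons of $N(\rho)$ only along exits. In particular $\rho$ has trivial stabilizer in $\Lambda$. There are finitely many $\Lambda$-orbits of marked mirrors, since each has an edge in $Y_2$.

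Next we close these mirrors up. For a representative $\rho \neq r$ of each orbit, use residual finiteness to choose a finite-index subgroup $\Lambda_\rho$ of its stabilizer in $W_0$ such that $F_\rho$ embeds in $\Lambda_\rho\bs N(\rho)$. Let $M_\rho$ be the union of the polygons of this quotient that are not in $F_\rho$. Attach each $M_\rho$ to $\Lambda\bs Y_3$ along the corresponding exits. The result is a compact complex $Z$ immersed in $W_0\bs\Sigma$. Since each exit has two top edges on either side, a path with three edges in $Z$ either lies in $\Lambda\bs Y_3$ or is the image of a path in some $\Lambda_\rho\bs N(\rho)$. So $Z$ is taut.

By Lemma \ref{taut}, the universal cover of $Z$ is a convex subcomplex of $\Sigma$, and $\pi_1Z$ is a quasiconvex subgroup of $W_0$ containing $\Lambda$. By separability and the virtual retraction, there is a finite-index subgroup $W_r$ that retracts onto $\pi_1Z$ and for which $Z$ embeds in $X:=W_r\bs\Sigma$. This gives (a). Call an edge of $Z$ marked if it is the image of a marked edge of $Y_3$, or of an edge of $\rho$ in $M_\rho$. Every polygon of $X$ containing such an edge lies in $Z$. Hence the image in $X$ of a marked mirror can be traced out within $Z$, and distinct $\Lambda$-orbits of marked mirrors have distinct images. This gives (b).

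To prove (c), we use {\it cocycles}, that is, labelings of the directed edges of a Salvetti complex by elements of $G$ that respect the $2$-cells. A cocycle on a connected subcomplex extends if and only if its holonomy homomorphism extends. Start with a cocycle $c$ on $\Sal(\Lambda\bs Y_1)$ whose holonomy is the identity of $G$. We extend $c$ over $\Sal(Z)$ so that meridians of unmarked edges have trivial holonomy.

In layer $2$, and then in layer $3$, label both directed edges over each leg by $1$. For a polygon of the layer, use (\ref{dihedral}) with the edges $e_1,\ldots,e_m$. The $x_i$ belonging to base edges have prescribed images. Send the other $x_i$ to $1$, except that if there are two marked base edges, send $x_4$ to the image of $(x_2x_1)^{-1}$. Then either $z$ is sent to $1$, or at most one $x_i$ has nontrivial image, so we obtain a homomorphism. It kills the meridians of both legs, because $e_{2m}$ is opposite to $e_m$ and $m>4$. Thus $c$ extends over the polygon as required. The meridians of the exits of a mirror $\rho$ now have holonomies conjugate to a single element $x \in G$. Over $M_\rho$, label by $x$ the edges that cross $\rho$ in one fixed direction, and label all other edges by $1$. This is a cocycle. After a change of gauge at the endpoints of the exits, it agrees with $c$ there.

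It remains to extend $c$ to $\Sal(X)$. In the geometric representation of $W$, with invariant form $B$, half-spaces correspond to roots. Let $\alpha$ be a root of $r$; it is fixed by $\Lambda$. For each mirror, choose the root $\beta$ with $B(\alpha,\beta)>0$, or choose one $\Lambda$-equivariantly if $B(\alpha,\beta)=0$. Orient its edges toward the corresponding half-space. The functional $B(\alpha,\cdot)$ does not vanish on the plane spanned by the roots of a polygon. Indeed, the reflection in $r$ would otherwise centralize the stabilizer of that polygon and so fix its center, and then $\alpha$ would lie in this plane, on which $B$ is definite. Hence the chosen roots of each polygon form a positive system. That is, both halves of its boundary are directed from one vertex to the opposite vertex. These orientations descend to the marked edges of $Z$.

Now label each marked edge of $Z$ by the value of $c$ on the directed edge agreeing with its orientation. Label each unmarked edge by the value of $c$ in either direction; the two choices are mutually inverse, so this is unambiguous. The labels around each polygon of $Z$ have trivial product, so we obtain a $G$-valued cocycle $c_0$ on $Z$ itself. Since $\pi_1X$ retracts onto $\pi_1Z$, it extends to $X$. Define a labeling of $\Sal(X)$ by $c$ on $\Sal(Z)$, and by the pullback of $c_0$ elsewhere. The two agree over unmarked edges, and a polygon outside $Z$ has no marked edges. So this labeling is a cocycle, and its holonomy is the desired retraction.
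\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are finitely many $W$-orbits of mirrors, and $W_0$ is normal. So we may choose the groups of Lemma \ref{retract} in such a way that all of them contain a finite-index normal subgroup $W'$ of $W$. Let $A'=\pi^{-1}(W')$. The {\it color} of a wall is its $A'$-orbit. Let $\mathcal{T}$ be the finite graph whose vertices are the colors, two colors being adjacent if some walls of these colors cross. It has no loops, by the choice of $W_0$.

For each color $\kappa$, choose a wall $h_\kappa$ of that color and the initial vertex $a_\kappa$ of one of its edges. We arrange that $a_\kappa=1$ for some $\kappa$. Apply Lemmas \ref{local} and \ref{retract} to the mirror $r$ below $h_\kappa$, using $a_\kappa$ as basepoint. We obtain a homomorphism $\Phi_\kappa : A' \rightarrow L_\kappa$ to a right-angled Artin group, and a standard subgroup $L_\kappa^0$, with the following property for $\gamma \in A'$:
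\begin{itemize}
\item[($*$)] Suppose $a_\kappa$ and $\gamma a_\kappa$ are joined over $N(r)^+$. Then $\Phi_\kappa(\gamma)=1$ only if $\gamma=1$, and $\Phi_\kappa(\gamma) \in L_\kappa^0$ if and only if $a_\kappa$ and $\gamma a_\kappa$ are joined over $N(r)$.
\end{itemize}
Indeed, by Lemma \ref{retract}(a), a path over $N(r)^+$ from $a_\kappa$ to $\gamma a_\kappa$ projects to a loop in $\Sal(\Lambda\bs N(r)^+)$, so that $\gamma \in G$. In particular, $\Phi_\kappa$ maps the stabilizer of $h_\kappa$ into $L_\kappa^0$.

Let $\Pi=\prod_\kappa L_\kappa$, let $\Phi=(\Phi_\kappa)_\kappa$, and let $\Pi_\kappa$ consist of the elements whose $\kappa$ coordinate lies in $L_\kappa^0$. Two vertices of $\widetilde{\mathcal{T}}$ are then adjacent exactly when their colors are. The formula
\[
v(\gamma h_\kappa)=(\kappa,\Phi(\gamma)\Pi_\kappa)
\]
defines an equivariant map from the walls to the vertices of $\widetilde{\mathcal{T}}$. Given an edge path in $C$, write down $v(h)^{\pm1}$ for each wall $h$ that it crosses, with sign given by the direction in which the edge is traversed. The two halves of a $2$-cell give the same commuting letters. So the resulting element of $\RA(\widetilde{\mathcal{T}})$ depends only on the endpoints $a,a'$ of the path, and we denote it by $\omega(a,a')$. By equivariance,
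\[
\theta : A' \rightarrow \RA(\widetilde{\mathcal{T}})\rtimes\Pi, \qquad \theta(\gamma)=\omega(1,\gamma)\,\Phi(\gamma),
\]
is a homomorphism. Its target is a right-angled Artin group by (\ref{semidirect}). We show that $\theta$ is injective.

Suppose $\theta(\gamma)=1$, so that $\omega(1,\gamma)=1$ and $\Phi(\gamma)=1$. The Cayley graph maps to the CAT(0) cube complex dual to the walls \cite{Sag}, whose squares correspond to pairs of crossing walls. We may therefore compute $\omega(1,\gamma)$ along a combinatorial geodesic in that complex. This gives
\[
v(h_1)^{\pm1}\cdots v(h_n)^{\pm1}=1,
\]
where $h_1,\ldots,h_n$ are the distinct walls separating $1$ from $\gamma$, and where any wall separating $h_i$ from $h_j$ appears between them in the list.

Suppose $n>0$. By the solution of the word problem in right-angled Artin groups, there are $i<j$ such that $v(h_i)=v(h_j)$ and all intermediate letters are adjacent to this vertex. After translating, we have $h_i=h_\kappa$ and $h_j=\gamma'h_\kappa$, where $\Phi_\kappa(\gamma') \in L_\kappa^0$. Let $r$ be the mirror below $h_\kappa$. A wall that separates $h_i$ from $h_j$, or that crosses one of them, has color adjacent to $\kappa$. Its mirror is therefore in the $W'$-orbit of a mirror crossing $r$, and in particular is not $r$. By Lemma \ref{retract}(b), a wall over a mirror in $\mathcal{B}$ neither equals nor crosses $h_i$ or $h_j$, and does not separate them. So no such wall separates $a_\kappa$ from $\gamma'a_\kappa$. By Lemma \ref{blocking}(a), these two vertices are joined over $N(r)^+$. By ($*$) they are joined over $N(r)$, and $\gamma' \in G_0$, so that $\pi(\gamma')$ preserves $r$ and its half-spaces. Since $h_i \neq h_j$, Lemma \ref{blocking}(b) provides a wall over $r$ separating $h_i$ from $h_j$, a contradiction.

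Hence no wall separates $1$ from $\gamma$. Take $\kappa$ with $a_\kappa=1$. Then Lemma \ref{blocking}(a), property ($*$) and the equality $\Phi_\kappa(\gamma)=1$ give $\gamma=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thin}]
A right-angled Artin group embeds in a right-angled Coxeter group \cite{DJ}, which, after adding free factors, we may take to be irreducible of rank at least $3$. The proof of the main theorem of \cite{Dou} embeds the latter in $\mathrm{O}(M;\mathcal{O}_K)$, where $K$ is a real quadratic field and $M$ is an indefinite symmetric matrix over $\mathcal{O}_K$ whose Galois conjugate is positive-definite. By Theorem \ref{main} and induction of representations, $A$ embeds in $\mathrm{O}(M\oplus\cdots\oplus M;\mathcal{O}_K)$. This is a uniform arithmetic lattice in an indefinite orthogonal group, and restriction of scalars embeds it in some $\mathrm{SL}_N(\mathbb{Z})$.

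Now let $|S| \geq 3$, and let $\mathbf{H}$ be the Zariski-closure of $A$ in this $\mathrm{SL}_N$. The $\mathbb{Q}$-points of $\mathbf{H}$ embed in a compact orthogonal group, and so include no nontrivial unipotent elements. Hence $\mathbf{H}^\circ$ is reductive, and the quotient $\mathbf{G}$ of $\mathbf{H}$ by its radical, which is a torus, is a semisimple $\mathbb{Q}$-anisotropic group. The image of $A$ is Zariski-dense in $\mathbf{G}$ and lies in an arithmetic subgroup $\Gamma$, which is a uniform lattice in $\mathbf{G}(\mathbb{R})$ \cite{Bor}. The group $A$ has cohomological dimension at most $2$ \cite{CD}, so is torsion-free, and it is acylindrically hyperbolic \cite{HaeXXL}. It therefore has no nontrivial abelian normal subgroup, and embeds in $\Gamma$. If it had finite index, it would act freely and cocompactly on a symmetric space of dimension at most $2$, and so would be a closed hyperbolic surface group. But $A$ is free or contains $\mathbb{Z}^2$.
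\end{proof}

\begin{remark}
Theorem \ref{main} also shows that Artin groups of XXL type are residually finite and virtually residually torsion-free nilpotent, and that they act properly on locally finite, finite-dimensional CAT(0) cube complexes. By the proof of Corollary \ref{thin}, they embed in compact Lie groups. On the other hand, the argument does not cover the labels $2$, $3$ and $4$, and it does not identify the group $\mathbf{G}(\mathbb{R})$, which may be disconnected or have compact factors.
\end{remark}

\begin{example}
Consider the group
\[
A=\langle a,b,c \mid ababa=babab,\ bcbcb=cbcbc,\ cacac=acaca\rangle .
\]
By Huang--Jankiewicz--Przytycki \cite{HJP}, no finite-index subgroup of $A$ acts geometrically on a CAT(0) cube complex. Thus the subgroup in Theorem \ref{main} cannot in general be taken to be the fundamental group of a {\it compact} special cube complex. For the same reason, $A$ is a thin group that is not abstractly commensurable with any right-angled Coxeter group.
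\end{example}

\end{document}
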